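\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\fm{{\mathfrak m}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cR{{\mathcal R}}
\def\covol{\operatorname{covol}}
\def\dist{\operatorname{dist}}
\newcommand{\di}[1]{\langle #1\rangle}

\begin{document}

\title[A criterion for Poisson pair correlation]
{An exact criterion for Poisson pair correlation of inhomogeneous quadratic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Q$ be a positive definite rational quadratic form in $k\ge2$ variables. We determine all $\alpha\in\RR^k$ for which the sequence $Q(m-\alpha)^{k/2}$, $m\in\ZZ^k$, has Poisson pair correlation, and we decide for every $\alpha$ whether the pair correlation density converges, oscillates boundedly, or is unbounded. For $k\ge3$ the answer involves approximation of $\alpha$ both by rational points and by rational subspaces of codimension two. We also determine all $\alpha$ for which the Poisson limit is reached at a polynomial rate. This sharpens a theorem of Marklof to a necessary and sufficient condition, and makes it effective in all dimensions.
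\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $k\ge2$, let $A$ be a positive definite symmetric $k\times k$ matrix with integer entries, and put $Q(x)=x\cdot Ax$. For $\alpha\in\RR^k$ the values $Q(m-\alpha)$, $m\in\ZZ^k$, are up to a constant factor the energy levels of a rational flat torus carrying the flux $\alpha$. The conjecture of Berry and Tabor \cite{BT} predicts Poisson statistics for typical $\alpha$. Our aim is to say exactly which $\alpha$ are typical as far as two-point correlations are concerned.

\subsection{}
The rescaled levels $X_m=Q(m-\alpha)^{k/2}$ have mean density $D=B_k/\sqrt{\det A}$, with $B_k$ the volume of the unit ball. Put
$$
R_2[a,b](X)=\frac1{DX}\#\{m\ne n:\ X_m,X_n\in[X,2X],\ X_m-X_n\in[a,b]\}.
$$
We call $\alpha$ {\em Poisson} if $R_2[a,b](X)\to D(b-a)$ as $X\to\infty$, for all $a\le b$.

Write $\|x\|$ for the euclidean norm and $\di{x}$ for the distance from a number or vector $x$ to the nearest integral one. The vector $\alpha$ is {\em of type $\kappa$} if $\di{q\alpha}\gg q^{1-\kappa}$ for all integers $q\ge1$. Our starting point is the following result, in which $\frac{k-1}{k-2}=\infty$ for $k=2$.

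\subsection{Theorem}\label{marklof}(Marklof \cite[Theorem 1.6]{M2}) {\em Let $Q(x)=\|x\|^2$. If $1,\alpha_1,\dots,\alpha_k$ are linearly independent over $\QQ$ and $\alpha$ is of type $\kappa<\frac{k-1}{k-2}$, then $\alpha$ is Poisson.}

\subsection{}
Marklof also showed that $R_2$ can diverge logarithmically for vectors of type $\frac{k-1}{k-2}$ with two rational coordinates \cite[\S8.1]{M2}. In dimension two, first treated in \cite{M1}, Margulis and Mohammadi \cite{MM} extended the theorem to all real forms and all $\alpha$ of finite type, apart from exact degeneracies. Str\"ombergsson and Vishe \cite{SV} made the case $k=2$ of Theorem \ref{marklof} effective. They raised the problems of doing so for $k\ge3$, and for vectors satisfying a rational relation. For tori without flux see \cite{EMM,KMW}.

\subsection{}
There turn out to be exactly three obstructions to the Poisson property.

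{\em Mirrors.} For primitive $v\in\ZZ^k$ let $g_v$ be the greatest common divisor of $Q(v)$ and the entries of $2Av$, and put
$$\xi_v=\dist(2Av\cdot\alpha,\,g_v\ZZ).$$
If $\xi_v=0$ we say that $\alpha$ {\em lies on a mirror} with normal $v$. A reflection then pairs a positive proportion of the levels with equal levels.

{\em Rational points.} Put $\fa=0$ if $k=2$, and
$$\fa=\limsup_{q\to\infty}\frac1{q\di{q\alpha}^{k-2}}\qquad(k\ge3).$$

{\em Flats.} By a {\em flat} we mean a rational affine subspace of $\RR^k$ of codimension two. It can be written as
\begin{equation}\label{flat}
S=\{x:\ f_1\cdot x=p_1/q,\ f_2\cdot x=p_2/q\},\qquad \gcd(p_1,p_2,q)=1,\quad q\ge1,
\end{equation}
where $f_1,f_2$ are part of a basis of $\ZZ^k$. The numbers $q$ and $\Delta=\|f_1\wedge f_2\|$ depend only on $S$. Put
$$
\Psi(S)=\Delta\, q\prod_{p\mid q}\Big(1+\frac1p\Big),\qquad \delta(S)=\dist(\alpha,S),
$$
the product being over primes. Set $\fb=\infty$ if $\alpha$ lies on a flat, and otherwise
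$$
\fb=\limsup_{\Psi(S)\to\infty}\frac{\log^+(1/\delta(S))}{\Psi(S)} .
$$
Neither $\fa$ nor $\fb$ depends on $Q$.

\subsection{Theorem}\label{main}{\em Let $\alpha\in\RR^k$ be arbitrary.

{\rm(i)} If $\fa=\fb=0$, then for all $a\le b$
$$\lim_{X\to\infty}R_2[a,b](X)=D(b-a)+c_\alpha\,{\bf 1}_{[a,b]}(0).$$
Here $c_\alpha=0$ if $\alpha$ lies on no mirror. Otherwise the normal $v$ is unique up to sign, and $c_\alpha=g_v/Q(v)$.

{\rm(ii)} If $0<\fa+\fb<\infty$, then $R_2[a,b](X)$ is bounded as $X\to\infty$ for every interval, and has no limit for some interval.

{\rm(iii)} If $\fa+\fb=\infty$, then $\limsup_{X\to\infty}R_2[-a,a](X)=\infty$ for every $a>0$.

In particular, $\alpha$ is Poisson if and only if $\fa=\fb=0$ and $\alpha$ lies on no mirror.}

\medskip
For $k=2$ the flats are the rational points, and the condition $\fb=0$ admits many Liouville vectors. For $k\ge3$ one may ask how much can be said in terms of $\di{q\alpha}$ alone.

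\subsection{Corollary}\label{logcor}{\em Let $k\ge3$ and suppose $\alpha$ lies on no mirror. For $\alpha$ to be Poisson it is necessary that $q\di{q\alpha}^{k-2}\to\infty$, and sufficient that $q\di{q\alpha}^{k-2}/\log q\to\infty$.}

\medskip
Theorem \ref{marklof} asks for $q\di{q\alpha}^{k-2}\gg q^\epsilon$. The logarithm in the corollary is optimal, so the condition on flats cannot be dropped:

\subsection{Theorem}\label{sharp}{\em For each $k\ge3$ there is an $\alpha$ which is not Poisson, although $1,\alpha_1,\dots,\alpha_k$ are linearly independent over $\QQ$ and $q\di{q\alpha}^{k-2}\gg\log q$.}

\medskip
Marklof's exponent reappears when one asks for a rate.

\subsection{Theorem}\label{rate}{\em The following are equivalent.

{\rm(i)} For some $\epsilon>0$ we have $R_2[a,b](X)=D(b-a)+O(X^{-\epsilon})$, uniformly for $a\le b$ in any bounded set.

{\rm(ii)} $\alpha$ is of some type $\kappa<\frac{k-1}{k-2}$, and for some $\nu>0$ we have $\xi_v\gg\|v\|^{-\nu}$ for all primitive $v$.}

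\subsection{Corollary}{\em Let $\alpha$ have algebraic coordinates. Then $\alpha$ is Poisson if and only if it lies on no mirror and $1,\alpha_1,\dots,\alpha_k$ span a space of dimension at least $k$ over $\QQ$. In that case the error is $O(X^{-\epsilon})$.}

\medskip
Indeed, if the dimension is smaller then $\alpha$ lies on a flat. Otherwise $\alpha$ is of every type $\kappa>\frac k{k-1}$, by the theorems of Roth and Schmidt \cite{Sch}, and Liouville's inequality bounds the nonzero $\xi_v$ from below. For the euclidean norm, $(\frac13,\sqrt2,\sqrt3)$ is an example.

The convergence statements are reduced to a single estimate in Section \ref{secres}. Their converses and Theorem \ref{sharp} are proved in Section \ref{seccounter}. We make no claim about irrational forms or higher correlations.

\section{Rescaling}\label{secres}

\subsection{}
Throughout,
$$X=N^k,\qquad L=N^{k-2},\qquad M=2\det A,\qquad e(t)=\exp(2\pi it).$$
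In the proof of Theorem \ref{smooth} implied constants depend only on $Q$. Elsewhere they may also depend on $\alpha$ and on a bounded set containing $a,b$.

Besides Minkowski's theorems we use three standard facts about a lattice $\Lambda$, its dual $\Lambda^*$, and a $j$-dimensional subspace $V$ spanned by vectors of $\Lambda$; see \cite{Cas}.

(G1) $\covol(V\cap\Lambda)=\covol(\Lambda)\covol(V^\perp\cap\Lambda^*)$.

(G2) If $V$ is spanned by lattice vectors of length $O(H)$, a ball of radius $H$ contains $O(H^j/\covol(V\cap\Lambda))$ points of $V\cap\Lambda$.

(G3) If the shortest nonzero vector of $\Lambda$ has length $s$, all successive minima of $\Lambda^*$ are $O(1/s)$.

\subsection{}
One direction of $m-n$ will be treated separately. Fix a primitive $v\in\ZZ^k$ and put $\cL=\ZZ^k\cap\RR Av$. For $m,n\in\ZZ^k$ write
$$y=A(m-n),\qquad z=\tfrac12(m+n)-\alpha,$$
so that $Q(m-\alpha)-Q(n-\alpha)=2y\cdot z$. For $F\in C_c^\infty(\RR^k\times\RR^k\times\RR)$ define
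\begin{align*}
\cR(F,N,v)&=N^{-k}\sum_{m-n\notin\ZZ v}F\Big(\frac yN,\frac zN,L\,y\cdot z\Big),\\
I(F)&=\frac1{\det A}\iiint F(x,w,s)\,\delta_0(x\cdot w)\,dx\,dw\,ds,
\end{align*}
where $\delta_0$ is the Dirac mass. The diophantine properties of $\alpha$ enter through
\begin{gather*}
\fm(N)=\min_{0\ne(d,r)\in\ZZ\times\ZZ^k}\big\|\big(d/L,\,N(d\alpha-r)\big)\big\|,\\
\beta(Y)=\sup_{S\text{ flat}}\frac{\log Y}{\Psi(S)(1+Y\delta(S))},\\
\cE(N)=(k-2)\,\fm(N)^{2-k}+\frac1N\int_1^N\beta(Y)\,dY .
\end{gather*}

\subsection{Theorem}\label{smooth}{\em There are a constant $C$ and a Schwartz norm $\|\cdot\|_*$, depending only on $Q$, with the following property. Let $\alpha$, $v$, $F$ be arbitrary, let $2\le R\le N^{1/C}$, and suppose that
$$\eta=\min\{\di{h\cdot\alpha}:\ h\in\ZZ^k\setminus\cL,\ \|h\|\le R^C\}$$
is positive. Then
$$
|\cR(F,N,v)-I(F)|\ll\|F\|_*\Big(R^{-1/2}+\frac{R^C}{\eta N^{1/3}}+\cE(N)\Big).
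$$}

To apply this we need two lemmas. The first is proved in \ref{dioproof}.

\subsection{Lemma}\label{dio}{\em
{\rm(a)} If $k\ge3$ and $\fa<\infty$, then for some $c>0$
$$\fm(N)^{k-1}\ge\min\Big(N,\ \inf_{q\ge c\sqrt N}q\di{q\alpha}^{k-2}\Big).$$

{\rm(b)} $\frac12\fb\le\limsup_{Y\to\infty}\beta(Y)\le\fb$.

{\rm(c)} $\beta(N^{k-1})\ll\fm(N)^{1-k}\log N$.

{\rm(d)} If $\fa=0$ and $\fb<\infty$, then $\liminf_{N\to\infty}\cE(N)=0$.}

\subsection{Lemma}\label{direction}{\em Let $R_2^v[a,b](X)$ be the contribution to $R_2[a,b](X)$ of the pairs with $m-n\in\ZZ v$. Uniformly in $v$,
$$R_2^v[a,b](X)\ll N^{-1}+\min\big(\|v\|^{-2},(N\xi_v)^{-1}\big).$$
If $\xi_v=0$, then $R_2^v[a,b](X)\to{\bf1}_{[a,b]}(0)\,g_v/Q(v)$.}

\begin{proof}
Write $m=n+jv$, where $0<|j|\ll N/\|v\|$. Then
\begin{equation}\label{line}
Q(m-\alpha)-Q(n-\alpha)=j(\ell-2Av\cdot\alpha),\qquad \ell=2Av\cdot n+jQ(v)\in g_v\ZZ,
\end{equation}
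and this difference must be $O(1)$. Given $j$ and $\ell$, the point $n$ lies in a translate of $\ZZ^k\cap(Av)^\perp$. This lattice has covolume $\asymp\|v\|$ and contains $k-1$ independent vectors of length $O(\|v\|)=O(N)$. By (G2) there are $O(N^{k-1}/\|v\|)$ choices of $n$.

Only $O(1)$ pairs $(j,\ell)$ have $|\ell-2Av\cdot\alpha|\ge\frac12$. There is at most one other $\ell$, and for it $|j|\ll\min(N/\|v\|,1/\xi_v)$. This proves the bound.

If $\xi_v=0$, that other value is $\ell=2Av\cdot\alpha$, and it gives $X_m=X_n$. An integer $j$ exists precisely when $2Av\cdot n\equiv\ell\bmod Q(v)$. These $n$ form a periodic set of density $g_v/Q(v)$, and only $O(N^{k-1})$ of them give $j=0$.
\end{proof}

\subsection{Theorem \ref{smooth} $\Rightarrow$ Theorem \ref{main} (i)}\label{deduce}
Put $w_\pm=w\pm\frac12A^{-1}x$ and $r_\pm=Q(w_\pm)$. The quotient $\varpi=(r_+^{k/2}-r_-^{k/2})/(r_+-r_-)$ extends to a smooth positive function of $r_\pm>0$. For $\phi\in C_c^\infty(0,\infty)$ and $\sigma\in C_c^\infty(\RR)$ take
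$$F(x,w,s)=\phi(r_+^{k/2})\,\phi(r_-^{k/2})\,\sigma(2\varpi s).$$
We have $r_+-r_-=2x\cdot w$ and $dx\,dw=\det A\,dw_+dw_-$, and $Q^{k/2}$ maps Lebesgue measure to $D$ times Lebesgue measure on $(0,\infty)$. Hence
\begin{equation}\label{unfold}
\begin{split}
\cR(F,N,v)&=\frac1X\sum_{m-n\notin\ZZ v}\phi\Big(\frac{X_m}X\Big)\phi\Big(\frac{X_n}X\Big)\sigma(X_m-X_n),\\
I(F)&=D^2\int\phi^2\int\sigma .
\end{split}
\end{equation}

Suppose $\fb<\infty$. Since $\alpha$ lies on no flat, the $h\in\ZZ^k$ with $h\cdot\alpha\in\QQ$ are collinear. Choose $v$ so that they all lie in $\cL$. The normal of a mirror through $\alpha$ can then only be $\pm v$, and $\eta>0$ for each $R$. Letting $N\to\infty$ and then $R\to\infty$ in Theorem \ref{smooth}, we get
$$\cR(F,N,v)=I(F)+O_F(\cE(N))+o(1).$$
Now approximate ${\bf1}_{[1,2]}$ and ${\bf1}_{[a,b]}$ from above and below by $\phi\ge0$ and $\sigma\ge0$. It follows that
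\begin{equation}\label{subseq}
(R_2-R_2^v)[a,b](X)\to D(b-a)\quad\text{along any sequence with }\cE(N)\to0,
\end{equation}
and that $R_2[a,b](X)$ is bounded if $\cE(N)$ is bounded.

By Lemma \ref{dio} (a) and (b), $\cE(N)$ is bounded if $\fa+\fb<\infty$ and tends to zero if $\fa=\fb=0$. With Lemma \ref{direction}, this proves (i) and the boundedness asserted in (ii). \qed

\subsection{Theorem \ref{main} $\Rightarrow$ Corollary \ref{logcor}}
The necessary condition says that $\fa=0$. Under the sufficient condition, Lemma \ref{dio} (a) gives $\fm(N)^{k-1}/\log N\to\infty$, so $\fb=0$ by (c) and (b). \qed

\subsection{Theorem \ref{smooth} $\Rightarrow$ sufficiency of (ii) in Theorem \ref{rate}}
Let $(d,r)$ attain $\fm=\fm(N)$. If $d=0$ then $\fm\ge N$. Otherwise $|d|\le\fm L$ and $\fm\ge N\di{d\alpha}\gg N(\fm L)^{1-\kappa}$. In either case
$$\fm^\kappa\gg N^{1-(k-2)(\kappa-1)},$$
and the exponent is positive. By Lemma \ref{dio} (c) there is $\epsilon>0$ with $\beta(Y)\ll Y^{-\epsilon}$ and $\cE(N)\ll N^{-\epsilon}$. In particular $\alpha$ lies on no flat. Taking $Y=1/\delta(S)$ when $\delta(S)\le\frac12$, we find $\delta(S)\gg\Psi(S)^{-1/\epsilon}$ for every flat.

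Put $H=R^C$. Let $h$ minimise $\di{h\cdot\alpha}$ over integer vectors with $0<\|h\|\le H$, and choose $v$ so that $h\in\cL$. Let $h'$ attain the minimum $\eta$, and let $\ell,\ell'$ be the integers nearest to $h\cdot\alpha$, $h'\cdot\alpha$. The flat $S=\{h\cdot x=\ell,\ h'\cdot x=\ell'\}$ has $q\Delta\le\|h\wedge h'\|\le H^2$. Thus $\Psi(S)\le H^4$, while $\delta(S)\le2H\eta$. Therefore $\eta\gg H^{-1-4/\epsilon}$.

With $R$ a small power of $N$, Theorem \ref{smooth} now gives an error $O(\|F\|_*N^{-\epsilon'})$, $\epsilon'>0$. In \eqref{unfold} smooth the characteristic functions on the scale $N^{-\epsilon''}$, so that $\|F\|_*\ll N^{O(\epsilon'')}$. For small $\epsilon''$ this yields a power saving for $R_2-R_2^v$. Finally, Lemma \ref{direction} gives
$$R_2^v[a,b](X)\ll N^{-1}+\min(\|v\|^{-2},\|v\|^\nu/N)\ll N^{-2/(\nu+2)}.\qed$$

\section{Outline of the proof of Theorem \ref{smooth}}

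Poisson summation in $z$ turns $\cR$ into a sum over pairs $(y,p)$ of integer vectors, twisted by $e(-p\cdot\alpha)$. The terms with $p=0$ give $I(F)$ (Section \ref{secpoisson}). The others are sorted according to whether $y$ and $p$ are parallel. This corresponds to the two types of orbits in \cite{SV}.

Non-parallel pairs, and parallel pairs in a direction of small height, cancel because of the twist (Section \ref{secosc}). For $k\ge3$ geometric series suffice. For $k=2$ we use Kloosterman sums, following the idea of \cite{Str,SV}.

What remains corresponds to the cusp of the homogeneous space in \cite[\S6]{M2}, and we parametrise it as is done there. The new step is to count all the resulting approximations to $\alpha$ as vectors of one lattice in $\RR^{k+1}$, and to sort them by the dimension $j$ of the span of the short vectors (Section \ref{secdio}). The dimensions $j\ge k$ are harmless for every $\alpha$. The dimensions $j\le k-2$ lead to $\fa$. In the critical dimension $j=k-1$ the span is a single flat, and this leads to $\fb$.

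\section{Poisson summation}\label{secpoisson}

\subsection{}
Put
$$\Phi(x,\zeta,u)=\iint F(x,w,s)\,e(-w\cdot\zeta-su)\,dw\,ds .$$
Only finitely many Schwartz seminorms of $\Phi$ will be used, and we normalise $F$ so that these are at most $1$. The letter $B$ denotes an exponent that may be taken as large as needed in terms of $k$.

Define $\omega(y,p)=e(\frac12p\cdot A^{-1}y)$ if $y\in A\ZZ^k$, and $\omega(y,p)=0$ otherwise. This function on $\ZZ^k\times\ZZ^k$ has period $M$ in every coordinate. For fixed $y$ we have $z=n+\frac12A^{-1}y-\alpha$. Poisson summation in $n$ gives the absolutely convergent expansion
\begin{equation}\label{poisson}
\cR(F,N,v)=\sum_{y\in\ZZ^k\setminus\cL}\ \sum_{p\in\ZZ^k}\omega(y,p)\,e(-p\cdot\alpha)\int_\RR\Phi\Big(\frac yN,N(p-Luy),u\Big)du .
\end{equation}
Write this as $\Sigma_0+\Sigma_1+\Sigma_2$, according as $p=0$, or $p\ne0$ is parallel to $y$, or $y\wedge p\ne0$.

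\subsection{Lemma}\label{zero}{\em $\Sigma_0=I(F)+O(N^{-1}\log N)$.}

\begin{proof}
The substitution $u=-t/N^k$ gives
$$\Sigma_0=N^{-k}\sum_{y\in A\ZZ^k\setminus\cL}\int\Phi(x,tx,-t/N^k)\,dt,\qquad x=y/N.$$
Let $G(x)=\int\Phi(x,tx,0)\,dt$. Then $G(x)\ll\|x\|^{-1}(1+\|x\|)^{-B}$ and $\nabla G(x)\ll\|x\|^{-2}(1+\|x\|)^{-B}$. The integral in $\Sigma_0$ differs from $G(x)$ by $O(N^{-k}\|x\|^{-2}(1+\|x\|)^{-B})$. Restoring the nonzero $y\in\cL$ costs $O(N^{1-k}\log N)$. Comparing the Riemann sum with its integral, we obtain $(\det A)^{-1}\int G+O(N^{-1}\log N)$. By Fourier inversion, $G(x)=\iint F(x,w,s)\delta_0(x\cdot w)\,dw\,ds$.
\end{proof}

\subsection{}
In $\Sigma_1$ write uniquely $y=ch$, $p=dh$ with $c\ge1$, $d\ne0$, $\gcd(c,d)=1$ and $h\in\ZZ^k\setminus\cL$. Substituting $u=d/(cL)-t/N^k$, we get
\begin{equation}\label{sigma1}
\Sigma_1=N^{-k}\sum_{c,d,h}\omega(ch,dh)\,e(-dh\cdot\alpha)\int\Phi\Big(\frac{ch}N,\frac{tch}N,\frac d{cL}-\frac t{N^k}\Big)dt .
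\end{equation}
Put $\rho=c(1+|t|)$. Let $\Sigma_1^\sharp$ be the part with $\rho\le N/R$, and $\Sigma_1^\flat$ the rest. For the integrand in \eqref{sigma1} we have
\begin{equation}\label{trivial}
\sum_d|\Phi(\cdots)|\ll cL\,(1+\rho\|h\|/N)^{-B}.
\end{equation}
Since $c\int(1+\rho/N)^{-3}dt=N(1+c/N)^{-2}$, we also have, for integers $l\ge1$,
\begin{equation}\label{csum}
\sum_{c\ge1,\ l\mid c}c\int\frac{dt}{(1+\rho/N)^3}\le\frac{N^2}l,\qquad
\sum_{c\ge1}\int\frac{dt}{(1+\rho/N)^3}\ll N\log N .
\end{equation}

\section{Cancellation}\label{secosc}

\subsection{Lemma}\label{coprime}{\em Let $c\ne0$ be an integer and $Z,E\ge1$. Let $\chi$ be a function on $\ZZ$ of period $M$ with $|\chi|\le1$, and let $|\phi(u)|+|\phi'(u)|\le(1+|u-u_0|)^{-2}$ for some $u_0$. If $\di{lM\theta}\ge\eta$ for all integers $1\le l\le E$, then
$$
\sum_{d\ne0,\ \gcd(c,d)=1}\chi(d)\,e(d\theta)\,\phi(d/Z)\ll\frac E\eta+(Z+|c|)\sum_{l\mid c,\ l>E}\frac1l .
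$$}

\begin{proof}
Allowing $d=0$ costs $O(1)$. By M\"obius inversion it suffices to bound, for each $l\mid c$, the sum over all $d\in l\ZZ$. For $l>E$ it is $O(1+Z/l)$, and $1\le|c|/l$. For $l\le E$, split it into $M$ progressions modulo $lM$ and sum by parts. This gives $O(1/\eta)$.
\end{proof}

\subsection{Proposition}\label{flatpart}{\em $\Sigma_1^\flat\ll R^{-1}+R^{4k+1}\eta^{-1}N^{-1}\log N$.}

\begin{proof}
If $\|h\|>R^2$, then $\rho\|h\|/N>\|h\|^{1/2}$. By \eqref{trivial} and \eqref{csum}, these $h$ contribute $\ll\sum_{\|h\|>R^2}\|h\|^{(3-B)/2}\ll R^{-1}$.

For each of the remaining $O(R^{2k})$ vectors $h$, apply Lemma \ref{coprime} with $\theta=-h\cdot\alpha$, $Z=cL$ and $E=R^{2k+1}$. Its hypothesis holds for large $C$, because $lMh\notin\cL$. The sum over $d$ is therefore
$$\ll(1+\rho/N)^{-3}\Big(\frac E\eta+cL\sum_{l\mid c,\ l>E}\frac1l\Big).$$
By \eqref{csum}, this $h$ contributes $\ll E\eta^{-1}N^{1-k}\log N+E^{-1}$.
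\end{proof}

\subsection{Proposition}\label{ranktwo}{\em $\Sigma_2\ll R^{-1}+R^C\eta^{-1}N^{-1/3}$, if $C$ is large enough.}

\subsection{Proof of Proposition \ref{ranktwo}}

\subsubsection{}
Group the terms according to the lattice $\cM=\ZZ y+\ZZ p$, of covolume $\Delta\ge1$. It has a basis of vectors of length $O(\Delta)$, so there are $O(Z^{2k})$ such lattices with $\Delta\le Z$.

Fix $\cM$ and one of the two orientations of the basis $(y,p)$. Let $x\mapsto x^\perp$ be the corresponding rotation through a right angle in the plane of $\cM$. Then $p=\tau y+\Delta y^\perp/\|y\|^2$ with $\tau=p\cdot y/\|y\|^2$. The substitution $u=\tau/L-t/N^k$ turns the integral in \eqref{poisson} into $N^{-k}W(y/N,\tau/L)$, where
$$W(x,u)=\int\Phi\Big(x,\ tx+\Delta\frac{x^\perp}{\|x\|^2},\ u-\frac t{N^k}\Big)dt .$$
If the argument of $\Phi$ has norm at most $K\ge1$, then $\|x\|$, $|t|\|x\|$ and $\Delta/\|x\|$ are at most $K$. So $\|x\|^{\pm1}$, $\Delta$, $|t|$ and $|u|$ are all at most $2K^2$. It follows that $W$ and its derivatives are
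\begin{equation}\label{Wdecay}
\ll(\Delta+\|x\|+\|x\|^{-1}+|u|)^{-B}.
\end{equation}

For fixed $y$, the vector $p$ runs over a translate of $\ZZ y$, and $\tau$ over a translate of $\ZZ$. Thus each $y$ contributes $O(N^{-2}\Delta^{-B}(1+\|y\|/N)^{-3})$, and $\cM$ contributes $O(\Delta^{-B})$. We may therefore discard all $\Delta>R$, with error $O(R^{-1})$. We may also drop the condition $y\notin\cL$, which excludes at most two primitive vectors of $\cM$. It remains to show, for $\Delta\le R$, that
\begin{equation}\label{goal}
N^{-k}\sum_{(y,p)}\omega(y,p)\,e(-p\cdot\alpha)\,W\Big(\frac yN,\frac\tau L\Big)\ll R^{-2k-1}+\frac{R^{O(1)}}{\eta N^{1/3}},
\end{equation}
the sum being over all oriented bases of $\cM$. Exponents written $O(1)$ do not depend on $C$.

\subsubsection{The case $k\ge3$}
Summing by parts in progressions modulo $M$, we see that the sum over $p$ is
$$\ll(1+\|y\|/N)^{-3}\min\big(L,\di{My\cdot\alpha}^{-1}\big).$$
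Choose $f\in\cM\setminus\cL$ of length $O(R)$ and put $E=\lceil R^{2k+1}\rceil$. Partition $\cM$ into strings $y,y+f,\dots,y+(E-1)f$. Each has diameter $O(N)$, and by the definition of $\eta$ at most one of its elements has $\di{My\cdot\alpha}<\eta/2$. The left side of \eqref{goal} is therefore $O(E^{-1}+(\eta L)^{-1})$. This suffices, as $L\ge N$.

\subsubsection{The case $k=2$: preparation}
Now $L=1$. Expand $\omega$ in characters of $(\cM/M\cM)^2$ and consider one of them. Applying a bounded integral matrix to a short basis, we find an oriented basis $f_1,f_2$ of $\cM$, of lengths $O(R)$, such that the character in the variable $y$ is trivial on $f_2$. For the rest of this proof write $y=af_1+bf_2$ and $p=cf_1+df_2$. We must estimate
$$N^{-2}\sum_{ad-bc=1}e\Big(\frac{ra}M+c\theta_1+d\theta_2\Big)W\Big(\frac yN,\tau\Big),$$
where $r\in\ZZ$ and $\theta_i\in-f_i\cdot\alpha+M^{-1}\ZZ$.

By \eqref{Wdecay} and $\|p\|\le|\tau|\|y\|+\Delta$, the sum of $|W|$ over all $y$ belonging to a given $p$ is $\ll N\|p\|^{-1}(1+\|p\|/N)^{-3}$. If $|c|\le2R^{-11}N$, then $p$ lies within $O(R^{-10}N)$ of the line $\RR f_2$. Treating $\|p\|\le R^{-5}N$ and $\|p\|>R^{-5}N$ separately, we find that these terms contribute $O(R^{-5})$. So we may insert a factor $\phi_0(R^{11}c/N)$, where $\phi_0$ is smooth, vanishes on $[-1,1]$, and equals $1$ outside $[-2,2]$.

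Since $y=\frac acp-\frac1cf_2$, the weight now has the form $w(c/N,d/N,a/c)$, where
\begin{gather*}
w(c',d',s)=\phi_0(R^{11}c')\,W(x,\tau),\\
P=c'f_1+d'f_2,\qquad x=sP-\frac{f_2}{N^2c'},\qquad\tau=\frac{P\cdot x}{\|x\|^2}.
\end{gather*}
Here $\|x\wedge P\|=\Delta/N^2$, so $\|P\|\le|\tau|\|x\|+\Delta/\|x\|$. Moreover $|c'|,|d'|\ll R\|P\|$, and $|sc'|\Delta=\|x\wedge f_2\|$ gives $|s|\ll R^{12}\|x\|$ on the support. By \eqref{Wdecay}, $w$ is a Schwartz function on $\RR^3$ whose seminorms are $\ll R^{O(1)}$.

For coprime $c,d$ let $\bar d$ be an inverse of $d$ modulo $c$. Then $a/c$ runs over $\bar d/c+\ZZ$. Poisson summation turns our sum into
$$
N^{-2}\sum_{\gcd(c,d)=1}\ \sum_{j\in\ZZ}e\Big(c\theta_1+d\theta_2+\frac{j\bar d}c\Big)\,\widehat w\Big(\frac cN,\frac dN,\frac{Mj-rc}M\Big),
$$
the Fourier transform being taken in the last variable.

\subsubsection{The case $k=2$: conclusion}
Weil's bound \cite[Corollary 11.12]{IK} says that the Kloosterman sum $S(i,j;c)$ is $O_\epsilon(|c|^{1/2+\epsilon}\gcd(i,j,c)^{1/2})$. The restriction of $e(d\theta)$ to at most $|c|$ consecutive integers has Fourier coefficients modulo $c$ of total size $O(\log2|c|)$. Hence, uniformly in $\theta\in\RR$ and for any interval $J$,
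$$\sum_{d\in J,\ \gcd(c,d)=1}e(d\theta+j\bar d/c)\ll(1+|J|/|c|)\,|c|^{2/3}\gcd(j,c)^{1/2}.$$
If $Mj-rc\ne0$, then $\gcd(j,c)\le|Mj-rc|$. Summing by parts in $d$, and then trivially over $j$ and $c$, we find that these terms contribute $O(R^{O(1)}N^{-1/3})$.

If $Mj=rc$, then $M'=M/\gcd(r,M)$ divides $c$, and $e(j\bar d/c)=e(r\bar d/M)$ depends only on $d$ modulo $M'$. These terms therefore have the form
$$N^{-2}\sum_{\gcd(c,d)=1}\chi(c,d)\,e(c\theta_1+d\theta_2)\,\widehat w(c/N,d/N,0),$$
where $|\chi|\le1$ and $\chi$ has period $M$ in both variables. Terms with $cd=0$ vanish because of the cutoff. At least one of $f_1,f_2$ is not in $\cL$. Apply Lemma \ref{coprime} in the corresponding variable, with $Z=N$, and sum trivially over the other. The result is $\ll R^{C_1}(E/(\eta N)+1/E)$ with an absolute constant $C_1$. We take $E=R^{C_1+5}$, which is permitted if $C$ is large. This proves \eqref{goal}. \qed

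\section{Diophantine conditions}\label{secdio}

\subsection{}\label{lattices}
For $1\le T\le N$ consider the mutually dual lattices
\begin{align*}
\Lambda_T&=\big\{\big(d/L,\ \tfrac NT(d\alpha-r)\big):\ (d,r)\in\ZZ\times\ZZ^k\big\},\\
\Lambda_T^*&=\big\{\big(L(\ell-h\cdot\alpha),\ \tfrac TNh\big):\ (\ell,h)\in\ZZ\times\ZZ^k\big\}.
\end{align*}
We have $\covol\Lambda_T=N^2T^{-k}$. Nonzero vectors have length at least $\fm(N)/T$ in $\Lambda_T$, and at least $T/N$ in $\Lambda_T^*$.

Let $S$ be the flat \eqref{flat}. The pairs $(\ell,h)$ such that $h\cdot x=\ell$ on $S$ define a primitive sublattice $\Lambda_T^*(S)$ of rank two. The vectors $h$ which occur form a subgroup of index $q$ in $\ZZ f_1+\ZZ f_2$. If $\alpha'$ is the point of $S$ nearest to $\alpha$, then $\ell-h\cdot\alpha=h\cdot(\alpha'-\alpha)$, and $\alpha'-\alpha$ lies in the plane of $f_1,f_2$. So
$$\covol\Lambda_T^*(S)=q\Delta\,(T/N)^2\sqrt{1+(LN\delta(S)/T)^2}.$$
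Let $\Lambda_T(S)$ be the sublattice of $\Lambda_T$ orthogonal to $\Lambda_T^*(S)$. It has rank $k-1$, and by (G1)
\begin{equation}\label{covol}
\covol\Lambda_T(S)\asymp q\Delta\,T^{2-k}\big(1+N^{k-1}\delta(S)/T\big).
\end{equation}
Its vectors satisfy $f_i\cdot r=dp_i/q$ for $i=1,2$, and therefore $q\mid d$.

Every primitive sublattice of $\Lambda_T$ of rank $k-1$ which contains a vector with $d\ne0$ is of the form $\Lambda_T(S)$. Indeed, take for $S$ the set of $x$ such that $(1,x)$ lies in the real span of its pairs $(d,r)$.

\subsection{Lemma}\label{key}{\em Call a vector of $\Lambda_T$ $c$-admissible if $d\ne0$ and $\gcd(c,d)\mid M$. Let $K\ge1$ and $1\le T\le N/R$, and let $n(c)$ be the number of $c$-admissible vectors of length at most $Kc$. Then
$$
\sum_{1\le c\le N/(RT)}\frac{n(c)}{(cT)^k}\ll\frac{K^{k+1}}{T^2}\Big(R^{-1/2}+(k-2)\fm(N)^{2-k}+\beta(N/T)\Big).
$$}

\begin{proof}
We consider only those $c$ with $n(c)>0$. Let $V_c$ be the span of all vectors of $\Lambda_T$ of length at most $Kc$, and split the sum according to $j=\dim V_c\ge1$.

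If $j=k+1$, then $n(c)\ll(Kc)^{k+1}T^kN^{-2}$ by (G2). These $c$ contribute $O(K^{k+1}R^{-2}T^{-2})$.

If $j=k$, then $\covol(V_c\cap\Lambda_T)\ge NT^{1-k}$ by (G1). By (G2) each term is $O(K^k/(NT))$, and these $c$ contribute $O(K^kR^{-1}T^{-2})$.

If $j\le k-2$, we use that the points of $\Lambda_T$ are at least $\fm(N)/T$ apart, and that $Kc\ge\fm(N)/T$. Hence $n(c)\ll(KcT/\fm(N))^{k-2}$. As $\sum c^{-2}$ converges, these $c$ contribute $O(K^{k-2}T^{-2}\fm(N)^{2-k})$. This case does not occur for $k=2$.

Finally let $j=k-1$. The spaces $V_c$ increase with $c$, so all these $c$ have the same $V_c$. By \ref{lattices}, $V_c\cap\Lambda_T=\Lambda_T(S)$ for one flat $S$. Put $Y=N/T\ge R$. By (G2) and \eqref{covol},
$$\frac{n(c)}{(cT)^k}\ll\frac{K^{k-1}}{T^2\,q\Delta(1+Y\delta(S))}\cdot\frac1c .$$
If $q>Y$, the sum over $c\le Y$ is $\ll K^{k-1}T^{-2}Y^{-1}\log Y\ll K^{k-1}T^{-2}R^{-1/2}$. Suppose $q\le Y$. Since $q\mid d$ on $\Lambda_T(S)$, the existence of a $c$-admissible vector forces $\gcd(c,q)\mid M$. By Mertens' theorem, the sum of $1/c$ over such $c\le Y$ is at most
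$$\prod_{p\le Y}\Big(1-\frac1p\Big)^{-1}\prod_{p\mid q,\ p\nmid M}\Big(1-\frac1p\Big)\ll\log Y\prod_{p\mid q}\Big(1+\frac1p\Big)^{-1}.$$
So these $c$ contribute $O(K^{k-1}T^{-2}\beta(Y))$.
\end{proof}

\subsection{Proposition}\label{cusp}{\em $\Sigma_1^\sharp\ll R^{-1/2}+\cE(N)$.}

\begin{proof}
First extend the sum in \eqref{sigma1} to all $h\in\ZZ^k$. By \eqref{trivial}, the terms with $h\in\cL$, including $h=0$, contribute
$$\ll N^{-2}\sum_cc\int_{\rho\le N/R}\frac N\rho\,dt=\frac2N\sum_{c\le N/R}\int_c^{N/R}\frac{d\rho}\rho\le\frac2R .$$

Put $T=1+|t|$, so that $\rho=cT$. The integrand in \eqref{sigma1} equals $G(\rho h/N)$, where
$$G(x)=\Phi\Big(\frac xT,\frac{tx}T,\frac d{cL}-\frac t{N^k}\Big).$$
As $|t|\le N$, the Schwartz seminorms of $G$ are $O((1+|d|/(cL))^{-B})$. Poisson summation in $h$, on each class modulo $M$, bounds the sum over $h$ by
$$\ll\Big(\frac N{cT}\Big)^k\sum_{r\in\ZZ^k}\Big(1+\frac{|Md|}{cL}+\frac{N\|Md\alpha-r\|}{cT}\Big)^{-B}.$$
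The vector of $\Lambda_T$ belonging to $(Md,r)$ is $c$-admissible. A dyadic decomposition of its length gives
$$\Sigma_1^\sharp\ll\frac1R+\sum_{K=1,2,4,\dots}K^{-B}\int_1^{N/R}\sum_{c\le N/(RT)}\frac{n(c)}{(cT)^k}\,dT .$$
Apply Lemma \ref{key}, and note that $\int_1^N\beta(N/T)T^{-2}dT=N^{-1}\int_1^N\beta(Y)\,dY$.
\end{proof}

\subsection{Proof of Lemma \ref{dio}}\label{dioproof}

(a) Let $(d,r)$ attain $\fm(N)$. We may assume $\fm(N)\le\sqrt N$, so that $d\ne0$ and $\di{d\alpha}\le N^{-1/2}$. As $\fa<\infty$, we have $|d|\di{d\alpha}^{k-2}\gg1$, whence $|d|\gg\sqrt N$. Finally
$$\fm(N)^{k-1}\ge\frac{|d|}L\big(N\di{d\alpha}\big)^{k-2}=|d|\di{d\alpha}^{k-2}.$$

(b) If $\alpha$ lies on a flat, then $\beta(Y)\to\infty$. Otherwise the lower bound follows by taking $Y=1/\delta(S)$. For the upper bound, $\log Y\le\log^+(1/\delta)+\log(1+Y\delta)$ gives
$$\frac{\log Y}{\Psi(1+Y\delta)}\le\frac{\log^+(1/\delta)+1}\Psi .$$
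We use this for $\Psi(S)>P$, with $P$ large. The flats with $\Psi(S)\le P$ form a locally finite family. So $\delta(S)$ is bounded below on it, and its contribution to $\beta(Y)$ is $O_P(Y^{-1}\log Y)$.

(c) Minkowski's theorem applied to $\Lambda_1(S)$, together with \eqref{covol}, gives $\fm(N)^{k-1}\ll\Psi(S)(1+N^{k-1}\delta(S))$ for every flat $S$.

(d) We claim that $\liminf\beta(Y)=0$. If not, then for some $\epsilon>0$ the sets
$$U_S=\{Y>1:\ \log Y>\epsilon\Psi(S)(1+Y\delta(S))\}$$
cover a half-line. They are open and bounded. By connectedness there are arbitrarily large $Y$ lying in $U_S\cap U_{S'}$ with $S\ne S'$.

Put $N=Y^{1/(k-1)}$. The lattice $\Lambda_1^*(S)$ has a basis with $\|h\|\ll q\Delta$. Its two vectors have length $\ll q\Delta(1+Y\delta(S))/N\ll_\epsilon N^{-1}\log N$. The same holds for $S'$, so $\Lambda_1^*$ has three independent vectors of this length. If $k\ge3$, its remaining successive minima are $O(1)$ by (a) and (G3). Hence $N^{-2}=\covol\Lambda_1^*\ll_\epsilon N^{-3}\log^3N$, which is false for large $N$. This proves the claim.

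By (b), $\beta$ is bounded. Also $\beta(Y)\le(N/Y)\beta(N)$ for $Y\le N$. So $N^{-1}\int_1^N\beta\le\epsilon\sup\beta+\beta(N)/\epsilon$ for every $\epsilon>0$. The first term of $\cE(N)$ tends to zero by (a), and (d) follows. \qed

\section{The main estimate}

\subsection{Proof of Theorem \ref{smooth}}
By \eqref{poisson},
$$\cR(F,N,v)=\Sigma_0+\Sigma_1^\flat+\Sigma_1^\sharp+\Sigma_2 .$$
Choose $C$ large enough for Propositions \ref{flatpart} and \ref{ranktwo}. These bound the second and fourth terms, and Proposition \ref{cusp} bounds the third. Lemma \ref{zero} evaluates the first, with error $N^{-1}\log N\ll R^{-1/2}$. All four estimates are uniform in $\alpha$ and $v$. The finitely many seminorms of $\Phi$ which they involve are dominated by one Schwartz norm of $F$. \qed

\section{Converse results and counterexamples}\label{seccounter}

The first lemma is a uniform version of the divergence found in \cite[\S8.1]{M2}. For rational points in the plane, the factor $q\prod_{p\mid q}(1+1/p)$ already appears in the related mean square computed by Bleher and Dyson \cite{BD}.

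\subsection{Lemma}\label{lower}{\em There are $c_1,C_2>0$, depending only on $Q$, such that for fixed $v$, all large $N$, and every flat $S$ with $\delta(S)\le N^{-k}$,
$$(R_2-R_2^v)\Big[-\frac{C_2}N,\frac{C_2}N\Big](X)\ge c_1\frac{\log N}{\Psi(S)}-N^{-1/5}.$$}

\begin{proof}
Let $\mathcal H$ be the set of primitive $h\in\ZZ f_1+\ZZ f_2$ for which the constant value $\ell$ of $h\cdot x$ on $S$ is an integer. Take $h\in\mathcal H$ with $N^{1/4}<\|h\|\le N^{1/2}$, and put $v'=(\det A)A^{-1}h\in\ZZ^k$. For large $N$, $v'$ is not parallel to $v$.

The integer points of the hyperplane $h\cdot z=\ell$ form a translate of a lattice of covolume $\|h\|$ and covering radius $O(\|h\|)$. The hyperplane passes within $\delta(S)$ of $\alpha$. So $\gg N^{k-1}/\|h\|$ of these points have $X_z\in[\frac54X,\frac74X]$. For each of them and for $1\le j\le\epsilon N/\|h\|$, with $\epsilon$ a small constant, put $m=z+jv'$ and $n=z-jv'$. Then $X_m,X_n\in[X,2X]$, and
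$$Q(m-\alpha)-Q(n-\alpha)=4j(\det A)(\ell-h\cdot\alpha)\ll N\delta(S).$$
Thus $X_m-X_n\ll1/N$. Different triples $(h,z,j)$ give different pairs $(m,n)$. So the left side in the lemma is $\gg\sum\|h\|^{-2}$, summed over our $h$.

After a change of the basis $f_1,f_2$ we may assume $p_2=0$. Then $\mathcal H$ consists of the vectors $h_1f_1+h_2f_2$ with $\gcd(h_1,h_2)=1$ and $q\mid h_1$. A planar lattice with minimum at least $l$ has $\pi H^2/\covol+O(H/l)$ nonzero points of length at most $H$, for $H\ge l$. By M\"obius inversion, the number of $h\in\mathcal H$ with $\|h\|\le H$ is
$$\sum_{l\le H}\mu(l)\Big(\frac{\pi H^2\gcd(l,q)}{\Delta\,l^2q}+O\Big(\frac Hl\Big)\Big)=\frac{6H^2}{\pi\Psi(S)}+O(H\log2H),$$
uniformly in $S$. Partial summation gives $\sum\|h\|^{-2}=\frac{3\log N}{\pi\Psi(S)}+O(N^{-1/4}\log N)$.
\end{proof}

\subsection{}
Rational points are detected by the form factor. Let $\varphi\ge0$ be a function with $\widehat\varphi\in C_c^\infty(\RR)$, and put
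\begin{equation}\label{form}
\begin{split}
\cK(\varphi,N)&=\frac1X\int\varphi(u)\Big|\sum_{X_m\in[X,2X]}e\big(LuQ(m-\alpha)\big)\Big|^2du\\
&=\frac1X\sum_{X_m,X_n\in[X,2X]}\widehat\varphi\big(L(Q(m-\alpha)-Q(n-\alpha))\big).
\end{split}
\end{equation}
With $x=X_m/X$ and bounded $s=X_m-X_n$, the argument of $\widehat\varphi$ is
\begin{equation}\label{arg}
\tfrac2kx^{2/k-1}s+O(1/X).
\end{equation}

\subsection{Lemma}\label{atom}{\em There are $\epsilon_0,c_0>0$, depending only on $Q$, such that for large $N$
$$\cK(\varphi,N)\ge c_0\sum_{q\ge1,\ N\di{q\alpha}\le\epsilon_0}\ \min_{|u-q/L|\le1/X}\varphi(u).$$}

\begin{proof}
Let $N\|q\alpha-r\|\le\epsilon_0$ with $r\in\ZZ^k$, and let $|Lu-q|\le\epsilon_0N^{-2}$. We have
$$q\big(Q(m-\alpha)-Q(n-\alpha)\big)\equiv-2A(m-n)\cdot(q\alpha-r)\pmod 1.$$
So any two phases in the exponential sum in \eqref{form} differ by $O(\epsilon_0)$ modulo $1$. For small $\epsilon_0$ that sum has modulus $\gg X$. These $u$ fill disjoint intervals of length $2\epsilon_0/X$.
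\end{proof}

\subsection{Lemma}\label{local}{\em Let $\pi_X$ be the measure with mass $1/X$ at $(X_m/X,X_m-X_n)$ for each pair $m\ne n$ with $X_m,X_n\in[X,2X]$. If $R_2[a,b](X)=R_\infty+o(1)$, then for $1\le x\le2$
$$\pi_X([1,x]\times[a,b])=DR_\infty(x-1)+o(1).$$
The same holds with both errors replaced by $O(X^{-\epsilon})$, $0<\epsilon<1$, uniformly for bounded $a,b$.}

\begin{proof}
Fix $H>4\max(|a|,|b|)$ and consider only pairs $m\ne n$ with $X_m-X_n\in[a,b]$. Let $P(J)$ count those with $X_m,X_n\in J$, and put $p(X)=P([X-H,X+H])$. Let $J_\pm=[\frac12X\pm\frac34H,\ X\pm\frac32H]$.

For large $X$, the pairs counted by $p(X)$ lie in $J_+$ and not in $J_-$. The pairs lying in $J_-$ and not in $J_+$ are counted by $p(X/2)$. Since $P(J_\pm)=\frac12DR_\infty X+o(X)$, we get
$$p(X)\le p(X/2)+P(J_+)-P(J_-)=p(X/2)+o(X).$$
Iteration gives $p(X)=o(X)$, so pairs near the endpoints of an interval are negligible. Summing over the intervals $[2^{-j-1}X,2^{-j}X]$, we find that $DR_\infty X+o(X)$ pairs have $X_m\le X$. Now take the difference of these counts at $xX$ and at $X$. The argument is unchanged with $O(X^{1-\epsilon})$ in place of $o(X)$.
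\end{proof}

\subsection{Proof of Theorem \ref{main} (ii) and (iii)}
Boundedness in (ii) was shown in \ref{deduce}.

\subsubsection{}
Suppose $\fb>0$. Apply Lemma \ref{lower} with $N=\delta(S)^{-1/k}$, or with arbitrary large $N$ if $\alpha\in S$. For every $a>0$ this gives
$$\limsup_{X\to\infty}\,(R_2-R_2^v)[-a,a](X)\ge c_1\fb/k .$$
This proves (iii) when $\fb=\infty$.

If $\fa=0$ and $0<\fb<\infty$, choose $v$ as in \ref{deduce}. By \eqref{subseq} and Lemma \ref{dio} (d), $(R_2-R_2^v)[-a,a](X)$ tends to $2Da$ along a sequence. By Lemma \ref{direction}, $R_2^v[-a,a](X)$ converges. So $R_2[-a,a](X)$ has no limit when $2Da<c_1\fb/k$.

\subsubsection{}
Suppose $\fa=\infty$, and fix $a>0$. Choose $\varphi\ge1$ on $[-2,2]$, with $\widehat\varphi$ supported so close to $0$ that $\cK(\varphi,N)\ll1+R_2[-a,a](X)$. Given an integer $J$, there are arbitrarily large $q$ for which $N=(Jq)^{1/(k-2)}$ satisfies $JN\di{q\alpha}\le\epsilon_0$. The terms $q,2q,\dots,Jq$ in Lemma \ref{atom} then give $\cK(\varphi,N)\ge c_0J$. This completes the proof of (iii).

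\subsubsection{}
Suppose $0<\fa<\infty$, and that $R_2[a,b](X)$ has a finite limit for every interval. By \eqref{form}, \eqref{arg} and Lemma \ref{local}, the limit $\cK(\varphi)=\lim_N\cK(\varphi,N)$ exists and is finite for every $\varphi$.

Put $u_*=2\epsilon_0^{2-k}/\fa$ and let $u_0\ge u_*$. Infinitely many $q$ satisfy $q\di{q\alpha}^{k-2}\le2/\fa$. For these define $N$ by $L=q/u_0$; then $N\di{q\alpha}\le\epsilon_0$. Lemma \ref{atom} gives
$$\cK(\varphi)\ge c_0\varphi(u_0)\qquad\text{for all $\varphi$ and all }u_0\ge u_*.$$
Fix $\varphi\ge1$ on $[u_*,u_*+1]$. For $1\le j\le J$ put
$$\varphi_j(u)=\varphi(u)\,\kappa_0\big(J(u-u_*)-j\big),\qquad\kappa_0(t)=\Big(\frac{\sin\pi t}{\pi t}\Big)^2.$$
Then $\widehat{\varphi_j}\in C_c^\infty(\RR)$ and $\varphi_j(u_*+j/J)\ge1$. Also $\sum_j\varphi_j\le\varphi$, because the integer translates of $\kappa_0$ sum to $1$. Hence $\cK(\varphi)\ge c_0J$ for all $J$, a contradiction. \qed

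\subsection{Necessity of (ii) in Theorem \ref{rate}}
Assume (i), with $\epsilon<1/k$. By Theorem \ref{main}, $\alpha$ lies on no mirror and no flat. Also
\begin{equation}\label{tiny}
R_2[-C'/N,C'/N](X)\ll_{C'}X^{-\epsilon}\qquad\text{for every }C'>0 .
\end{equation}

\subsubsection{}
Suppose the condition on $\xi_v$ fails. Then for any $\nu>3k$ there are arbitrarily long $v$ with $\xi_v\le\|v\|^{-\nu}$. Put $X=\|v\|^\nu$, and let $\ell\in g_v\ZZ$ be nearest to $2Av\cdot\alpha$. Since $N\ge\|v\|^3$, there are $\gg X/\|v\|^2$ points $n$ with $X_n\in[\frac54X,\frac74X]$ for which $j=(\ell-2Av\cdot n)/Q(v)$ is a nonzero integer. Here $j\ll N$. By \eqref{line}, $m=n+jv$ satisfies $X_m-X_n\ll N^{k-1}\xi_v\le1/N$. So the left side of \eqref{tiny} is $\gg X^{-2/\nu}$ for a suitable $C'$. This is a contradiction for large $\nu$.

\subsubsection{}
Let $k=2$, and suppose $\alpha$ is not of finite type. For any $\nu$ there are flats with $\Psi(S)$ arbitrarily large and $\delta(S)\le\Psi(S)^{-\nu}$. For large $\nu$, Lemma \ref{lower} with $X=\Psi(S)^\nu$ contradicts \eqref{tiny}.

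\subsubsection{}
Let $k\ge3$, and suppose $\alpha$ is of no type less than $\frac{k-1}{k-2}$. Fix $0<\tau<\epsilon/6$. There are infinitely many $q$ such that $N\di{q\alpha}\le\epsilon_0$, where $N$ is defined by $L=q^{1-\tau}$. Put $u_0=q^\tau$ and $\varphi(u)=\varphi_0(J(u-u_0))$. Here $\varphi_0$ is a fixed test function with $\varphi_0(0)=1$, and $J$ is a large constant. By Lemma \ref{atom}, $\cK(\varphi,N)\ge c_0-o(1)$.

On the other hand, the terms $m=n$ in \eqref{form} give $O(1/J)$. By Lemma \ref{local}, $\pi_X$ differs from $D^2dx\,ds$ by $O(X^{-\epsilon})$ on rectangles in a fixed bounded set. The function $\widehat\varphi$ is bounded, has fixed support, and has derivative $O(u_0)$. Using \eqref{arg} and a partition into squares of side $\asymp X^{-\epsilon/3}$, we find that the terms $m\ne n$ give
$$D^2\int_1^2\!\!\int_\RR\widehat\varphi\big(\tfrac2kx^{2/k-1}s\big)\,ds\,dx+O_J(u_0X^{-\epsilon/3})=O(\varphi(0))+o(1)=o(1).$$
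For large $J$ this is a contradiction. \qed

\subsection{Proof of Theorem \ref{sharp}}

\subsubsection{}
Put $n=k-2$, $q_1=4$, $q_{j+1}=2^{q_j}$, and
$$\alpha_1=\sum_{j\text{ odd}}\frac1{q_j},\qquad\alpha_2=\sum_{j\text{ even}}\frac1{q_j},\qquad\alpha=(\alpha_1,\alpha_2,\gamma),$$
with $\gamma\in[0,1]^n$ to be chosen. If an integral combination of $\alpha_1,\alpha_2$ is an integer, multiplication by $q_j$ shows that its tail beyond the index $j$ vanishes for all large $j$. So $1,\alpha_1,\alpha_2$ are linearly independent over $\QQ$.

Truncating both series at the index $j$ defines a flat with $\Psi=\frac32q_j$ and $\delta\le2^{1-q_j}$. Hence $\fb>0$, and $\alpha$ is not Poisson for any $\gamma$. It remains to choose $\gamma$ so that linear independence holds and
$$\di{d\alpha}\gg\epsilon_d:=\Big(\frac{\log d}d\Big)^{1/n}\qquad(d\ge4).$$
Let $\cD_1$ be the set of $d$ with $q_j\le d<q_{j+1}$ and $q_j\mid d$ for some $j$. Put $\theta=\alpha_1+\alpha_2$, and let $\cD_2$ be the set of all other $d\ge4$ with $\di{d\theta}\le\epsilon_d$. Outside $\cD_1\cup\cD_2$ we already have $\di{d\alpha}\ge\frac12\epsilon_d$.

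\subsubsection{}
We count the elements of $\cD_2$ in $[Z,2Z]\cap[q_j,q_{j+1})$, for large $Z$. At most two values of $j$ occur. These elements satisfy $\di{d\theta}\le\epsilon:=Z^{-1/(2n)}$. Write $\theta=p_j/q_j+\zeta$, where $p_j$ is odd and $0<\zeta<2/q_{j+1}\le2/q_j^2$.

If $\epsilon q_j\ge\frac12$, any $q_j$ consecutive integers contain $O(\epsilon q_j)$ solutions, and the count is $O(\epsilon Z)$.

If $\epsilon q_j<\frac12$, a solution with $q_j\nmid d$ forces $d\zeta\ge1/(2q_j)$. Then $1/\zeta\ll Zq_j$, and so $q_j\ll\log Z$. Since $d\zeta<2$, each class modulo $q_j$ contains $O(1+\epsilon/(q_j\zeta))$ solutions. The count is therefore $O(\epsilon Z\log Z)$.

It follows that $\sum_{d\in\cD_2}d^n(\epsilon_d/d)^s<\infty$ for some $s<n$. So the set of $\gamma$ with $\di{d\gamma}\le\epsilon_d$ for infinitely many $d\in\cD_2$ has Hausdorff dimension at most $s$. The $\gamma$ for which linear independence fails lie on countably many hyperplanes. It thus suffices to find a set of dimension greater than $\max(s,n-1)$ on which $\di{d\gamma}\gg\epsilon_d$ for all $d\in\cD_1$.

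\subsubsection{}
We use the simplex argument of Davenport and Schmidt. Fix a large even integer $b$ and a small $c>0$. Say that $d\in\cD_1$ has level $i\ge0$ if $b^{-i-1}<c\epsilon_d/d\le b^{-i}$. As $\epsilon_d$ decreases, the ratio of two integers of the same level is at most $b$.

Consider a cube of side $b^{-i}$, and the points $r/d$ within distance $b^{-i}$ of it, where $r\in\ZZ^n$ and $d$ has level $i$. These points lie on a hyperplane. For otherwise $n+1$ of them span a simplex. If the least of their denominators is $d\in[q_j,q_{j+1})$, then all are divisible by $q_j\ge\log d$. So the simplex has volume at least
$$\frac{\log d}{n!\,(bd)^{n+1}}=\frac{(\epsilon_d/d)^n}{n!\,b^{n+1}}>(3b^{-i})^n,$$
provided $c$ is small in terms of $b$ and $n$. This is impossible.

Divide the cube into $b^n$ equal subcubes, and retain $b^n/2$ of them at distance at least $b^{-i-1}$ from the hyperplane. Starting from $[0,1]^n$ and iterating, we obtain a Cantor set of Hausdorff dimension $n-\log2/\log b$. On it, $\di{d\gamma}\ge c\epsilon_d/b$ for all $d\in\cD_1$. For large $b$ its dimension exceeds $\max(s,n-1)$. \qed

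\end{document}
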